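\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

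\title{Formation, slow motion and boundary attachment of bubbles for the nonlocal Allen--Cahn equation in $n$ dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the metastable dynamics of the nonlocal Allen--Cahn equation in a bounded domain of $\R^n$, for every $n\ge2$, starting from an arbitrary measurable set that is small compared with its distance from the boundary. No bound on the initial energy is assumed. The solution first becomes a single spherical bubble. Unless its center lies on the cut locus, the bubble then travels along a straight line to the nearest boundary point, and finally attaches to the boundary. We obtain its velocity and its exponentially long lifetime up to a factor $1+o(1)$, which proves the law derived formally by Ward. The main tools are a moving plane argument that remains valid over exponentially long times, and a \L ojasiewicz inequality at a ball tangent to the boundary that is uniform in the interaction length.
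\end{abstract}

\section{Introduction}

We consider the nonlocal Allen--Cahn equation
\beq\label{NLAC}
\begin{cases}
\partial_t u_\e=\e^2\Delta u_\e-W'(u_\e)+\e\la_\e &\text{in }\Omega\times(0,\infty),\\
\partial_\nn u_\e=0&\text{on }\partial\Omega\times(0,\infty),\\
u_\e=u_{0,\e}&\text{on }\Omega\times\{0\},
\end{cases}
\qquad \la_\e=\frac1{\e|\Omega|}\int_\Omega W'(u_\e)\,dx,
\eeq
in a smooth bounded domain $\Omega\subset\R^n$, $n\geq 2$, with outer normal $\nn$. The potential $W$ has two wells of equal depth at $\pm1$. This model of phase separation, due to Rubinstein and Sternberg \cite{RS}, conserves $\int_\Omega u_\e$ and decreases the energy
\[
G_\e[u]:=\int_\Omega \frac\e2|\nabla u|^2+\frac1\e W(u)\,dx .
\]
On the time scale $\e^{-2}$, smooth interfaces move by volume--preserving mean curvature flow \cite{CHL}. Balls, and unions of equal balls, are at rest for that flow. What happens to them is decided on much longer time scales.

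For the Allen--Cahn equation in one dimension these time scales are well understood. Carr and Pego \cite{CP} and Fusco and Hale \cite{FH} found the exponentially small velocities of the transition layers. Bronsard and Kohn \cite{BK} and Grant \cite{Grant} proved slowness from energy estimates alone. Chen \cite{Chen} followed general solutions through the generation, the motion and the annihilation of layers.

In higher dimensions there have been two approaches. The first works close to an explicit family of profiles. Alikakos and Fusco \cite{AF} and Alikakos, Bronsard and Fusco \cite{ABF} constructed exponentially slow bubbles for the Cahn--Hilliard equation, and their drift toward the boundary was studied further in \cite{AFK}. For \eqref{NLAC}, Ward \cite{Ward} derived by formal asymptotics an explicit law for the motion of a bubble toward the nearest boundary point. Alikakos, Chen and Fusco \cite{ACF} described planar droplets that are already attached to the boundary. The second approach is variational. Using the second--order $\Gamma$--limit of \cite{LM1}, Murray and Rinaldi \cite{MR} showed that data with almost optimal energy, close to a local perimeter minimizer, stay close to it for times of order $\e^{-1}$, and indeed $o(\e^{-2})$; see also \cite{LM2}. Their result needs no ansatz, but it ends where the curvature flow begins. In the whole space and for fixed $\e$, Bonforte, Maggi and Restrepo \cite{BMR} proved that compactly supported solutions of a related equation converge to one bubble, with no estimate of the time this takes as $\e\to0^+$.

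These works leave open whether the exponentially slow bubble describes general solutions of \eqref{NLAC} or only specially prepared ones, how long it lives, and how it ends. We answer the three questions for all data that are localized away from the boundary.

To state the results, let $q$ be the decreasing solution of $q''=W'(q)$ with $q(\mp\infty)=\pm1$ and $q(0)=0$, and put
\[
\sigma:=\int_{-1}^1\sqrt{2W}=\int_\R (q')^2,\qquad \nu_0:=\sqrt{W''(-1)},\qquad A:=\lim_{s\to\infty}e^{\nu_0s}(1+q(s)).
\]
For a measurable set $E$ let $u_E:=2\chi_E-1$. Our assumption on the data is
\beq\label{data}
\limsup_{\e\to0^+}\|u_{0,\e}\|_{L^\infty}\le1,\qquad u_{0,\e}\to u_E\ \text{ in }L^1(\Omega),\qquad |E|=\omega_n\rho^n>0,
\eeq
where $\omega_n$ is the volume of the unit ball. For every large $r$ there is a radial solution $U_r$ of $\Delta U_r=W'(U_r)-\la_r$ in $\R^n$ which vanishes for $|x|=r$ and decreases to a constant $a_r$ near $-1$ (Proposition \ref{bubbles}). The mass selects a radius $r_\e$, with $\rho_\e:=\e r_\e\to\rho$, through
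\beq\label{radius}
a_{r_\e}|\Omega|+\e^n\int_{\R^n}(U_{r_\e}-a_{r_\e})\,dx=\int_\Omega u_{0,\e}\,dx .
\eeq
The \emph{bubble} centered at $y$, and its rate of decay, are
\[
\UU_{\e,y}(x):=U_{r_\e}\Big(\frac{x-y}\e\Big),\qquad \nu_\e:=\sqrt{W''(a_{r_\e})}.
\]

Our first main result is that a single bubble always forms.

\begin{theorem}\label{formation}
Assume \eqref{dom}--\eqref{w2}. There are constants $K_0$ and $K\geq 2+K_0/\nu_0$, depending only on $n$ and $W$, with the following property. Let $B_{KR}(x_0)\subset\Omega$ and let $E\subset B_R(x_0)$ be any measurable set of positive measure. Suppose that \eqref{data} holds and that $u_{0,\e}\to-1$ uniformly in $\Omega\setminus B_R(x_0)$. Then for $\e$ small there are times $1\le t_\e\le e^{K_0R/\e}$ and points $x_\e$, with $\limsup_{\e\to 0^+}|x_\e-x_0|\le R$, such that
\[
\|u_\e(t_\e)-\UU_{\e,x_\e}\|_{L^\infty(\Omega)}\le e^{-R/(2\e)} .
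\]
\end{theorem}

The set $E$ may have infinite perimeter, and the data may have infinite energy. No genericity is assumed either. For example, two equal balls placed symmetrically also become one bubble.

Let $d(x):=\dist(x,\partial\Omega)$. We call $x\in\Omega$ \emph{regular} if it has a unique nearest point $p(x)\in\partial\Omega$ and the principal curvatures $k_1,\dots,k_{n-1}$ of $\partial\Omega$ at $p(x)$, taken positive when $\Omega$ is a ball, satisfy $k_id(x)<1$. The regular points are those off the cut locus, and they form an open set of full measure \cite{LN}. At such points define
\beq\label{speed}
S_\e(x):=\frac{2\nu_0^2A^2}{\sigma\omega_n}\Big(\frac{\pi\e}{\nu_0d(x)}\Big)^{\frac{n-1}2}\prod_{i=1}^{n-1}\big(1-k_id(x)\big)^{-\frac12}\exp\Big(-\frac{2\nu_\e(d(x)-\rho_\e)}\e\Big).
\eeq
The next two theorems apply to bubbles of any size.

\begin{theorem}\label{drift}
Assume \eqref{dom}--\eqref{w2} and \eqref{data}. There is $N=N(n,W)$ with the following property. Suppose that $t_\e\ge1$, that $x_\e\to x_*$ with $x_*$ regular and $d(x_*)>\rho$, and that
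\beq\label{close}
\|u_\e(t_\e)-\UU_{\e,x_\e}\|_{L^\infty(\Omega)}\le\e^N .
\eeq
Then for $\e$ small there are times $t_\e^*$ and $C^1$ curves $X_\e:[t_\e,t_\e^*]\to\Omega$ such that $X_\e(t_\e)=x_\e+o(\e)$, $\|u_\e(t)-\UU_{\e,X_\e(t)}\|_{L^\infty}\le\e^2$ on $[t_\e,t^*_\e]$, and
\beq\label{ward}
\dot X_\e=\e S_\e(X_\e)\big(\nn(p(X_\e))+o(1)\big)\qquad\text{uniformly on }[t_\e+\e^{-4},t_\e^*].
\eeq
The curves converge to the segment from $x_*$ to $x^*:=p(x_*)-\rho\,\nn(p(x_*))$. Moreover, $d(X_\e(t^*_\e))-\rho_\e=O(\e|\log\e|)$ and
\beq\label{life}
t_\e^*-t_\e=(1+o(1))T_\e,\qquad T_\e:=\frac1{2\nu_0S_\e(x_\e)} .
\eeq
\end{theorem}

The limiting ball $B:=B_\rho(x^*)$ is tangent to $\partial\Omega$ at $p(x_*)$, and it is still at rest for the curvature flow. We show that the solution nevertheless attaches to the boundary. Let $P$ denote perimeter and set
\[
\tau_\e(\beta):=\inf\{t>0:\ G_\e[u_\e(t)]\le\sigma P(B)-\beta\}.
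\]

\begin{theorem}\label{attach}
Under the assumptions of Theorem \ref{drift} there are $\beta_0,C>0$ such that, for every $0<\beta\le\beta_0$ and $\e$ small,
\[
t_\e^*\le\tau_\e(\beta)\le t_\e^*+\e^{-C},\qquad \sup_{t_\e^*\le t\le\tau_\e(\beta)}\|u_\e(t)-u_B\|_{L^1(\Omega)}\le C\beta^{\frac1{n-1}}+o(1).
\]
For any times $s_\e\ge\tau_\e(\beta)$, the family $u_\e(s_\e)$ is relatively compact in $L^1(\Omega)$, and each limit is of the form $u_F$ with $|F|=|B|$ and $\HH^{n-1}(\partial^*F\cap\partial\Omega)\ge\beta/\sigma$.
\end{theorem}

In Theorem \ref{formation} we have $d(x_\e)-\rho_\e\ge(K-2)R-o(1)$, so the formation time is negligible compared with $T_\e$. This gives the following.

\begin{corollary}\label{all}
In the setting of Theorem \ref{formation}, suppose that $\overline{B}_R(x_0)$ consists of regular points. Then every sequence $\e\to0^+$ has a subsequence along which Theorems \ref{drift} and \ref{attach} apply, and the solution attaches to the boundary at time $\tau_\e(\beta)=(1+o(1))T_\e$. For $W(s)=\frac14(1-s^2)^2$,
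\[
T_\e=\frac{\omega_n}{48}\Big(\frac{\sqrt2\,d(x_\e)}{\pi\e}\Big)^{\frac{n-1}2}\prod_{i=1}^{n-1}\big(1-k_id(x_\e)\big)^{\frac12}\exp\Big(\frac{2\nu_\e(d(x_\e)-\rho_\e)}\e\Big).
\]
\end{corollary}

\begin{remark}
Formula \eqref{ward} is the law predicted in \cite{Ward}. Near the cut locus it is replaced by \eqref{general} below. Some restriction on $x_*$ is necessary, since a radial solution in a ball has its center at rest. We do not optimize $K$, and we do not treat the sliding of the droplet after attachment, or the Cahn--Hilliard equation.
\end{remark}

To our knowledge, these are the first results in dimension $n\ge2$ that follow unprepared solutions of \eqref{NLAC} through the entire metastable stage, and the first proof of attachment.

Theorem \ref{formation} rests on the fact that $\la_\e$ is constant in space, so that a solution can be compared with its reflections. This was used in the whole space in \cite{Fe,BMR}, and for the limit flow in \cite{KK}; see \cite{Po} for parabolic moving planes and \cite{CR} for quantitative versions of the method. In a bounded domain the reflection inequalities are only approximate, and instabilities could amplify the error during the exponentially long time that is needed. We show that the error is instead halved at each time step, for every plane that stays exponentially little away from the center of mass. Theorem \ref{drift} uses the modulation and spectral approach of \cite{CP,AF,ABF}, with a boundary corrector accurate enough to capture the prefactor. That approach fails just before contact. For Theorem \ref{attach} we bound the gain in energy by the energy of the trace on $\partial\Omega$, and bound the latter by the dissipation. The argument then concludes as in \cite{Si}.

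Section 2 contains the assumptions and the construction of the bubbles. Theorems \ref{formation}, \ref{drift} and \ref{attach} are proved in Sections 3, 4 and 5, respectively.

\section{Assumptions and Preliminaries}

We assume that $n\ge2$ and
\begin{align}
&\Omega\subset\R^n\text{ is open, bounded and connected, with }\partial\Omega\text{ of class }C^4;\label{dom}\\
&W\in C^4(\R;[0,\infty))\text{ vanishes exactly at }\pm1,\text{ and }W''(\pm1)>0;\label{w1}\\
&W'\text{ has exactly three zeros, and }|W'(s)|\to\infty\text{ as }|s|\to\infty.\label{w2}
\end{align}
Fix $\theta_0\in(0,\frac14)$ and $\kappa\in(0,\frac1n)$ such that $W''\ge2\kappa$ within distance $2\theta_0$ of $\pm1$, and let $\Lambda:=\max_{[-2,2]}|W''|$. Constants $c,C>0$ do not depend on $\e$. All statements and proofs apply equally along any sequence $\e\to0^+$.

We work in stretched variables. Let $L:=1/\e$, $D:=L\Omega$ and $u(x,t):=u_\e(\e x,t)$. Then
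\beq\label{eq}
\partial_tu=\Delta u-W'(u)+\la(t)\ \text{ in }D,\qquad\partial_\nn u=0\ \text{ on }\partial D,\qquad\la(t)=\frac1{|D|}\int_DW'(u).
\eeq
We write $G(u):=\int_D\frac12|\nabla u|^2+W(u)=L^{n-1}G_\e[u_\e]$. The symbols $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(D)$. Since $\partial D$ is uniformly smooth, the constants in local elliptic, parabolic and trace estimates do not depend on $L$.

We use three classical facts.
\begin{itemize}
\item[(a)] A uniformly bounded family with $G_\e$ bounded is relatively compact in $L^1(\Omega)$. Each limit has the form $u_F$, and $\sigma P(F;\Omega)\le\liminf G_\e$ along the corresponding subsequence \cite{Mo}.
\item[(b)] If $f_j\to f$ in $L^1(\Omega)$ and $|Df_j|(\Omega)\to|Df|(\Omega)<\infty$, then the traces converge in $L^1(\partial\Omega)$ \cite[Theorem 3.88]{AFP}.
\item[(c)] Let $M$ be $D$ or a component of $\partial D$, and let $k=\dim M$. If a Lipschitz function $f$ vanishes on half of $M$, then $\|f\|_{L^{k/(k-1)}(M)}\le C\|\nabla f\|_{L^1(M)}$. By scaling, $C$ is independent of $L$.
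\end{itemize}

\subsection{Regularity of Solutions and Gradient Flow Structure}

If the datum takes values in an interval on which $W'$ attains its minimum at the left endpoint and its maximum at the right endpoint, then \eqref{eq} has a global solution with values in that interval, and it is classical for $t>0$; see \cite{RS} and \cite[Section 2.2]{MR}. By \eqref{w2}, solutions satisfying \eqref{data} are therefore uniformly bounded. They conserve mass, and
\beq\label{diss}
\frac d{dt}G(u(t))=-\|\partial_tu(t)\|^2 .
\eeq

\begin{lemma}\label{apriori}
Assume \eqref{data}. Then $G(u(1))=o(L^n)$ and, uniformly in $t\ge0$,
\[
\int_DW(u)=o(L^n),\qquad\la=o(1),\qquad|u|\le1+o(1),\qquad|\{u>-1+\theta\}|=(|E|+o(1))L^n
\]
for each fixed $\theta\in(0,2)$. Moreover, $\|\nabla u(t)\|_\infty\le C$ for $t\ge1$, and
\beq\label{ut}
\|\partial_tu(t)\|_\infty\le C\|\partial_tu\|_{L^2(D\times(t-1,t))}\qquad\text{for }t\ge2 .
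\eeq
\end{lemma}

\begin{proof}
Mollify $u_E$ at scale $\sqrt\e$, stretch, and add a constant. This gives a function $v$ with the mass of $u$ and with $\|u(0)-v\|^2+G(v)=o(L^n)$. As $W''$ is bounded on the range of $u$ and $v$,
\[
\frac12\frac d{dt}\|u-v\|^2\le G(v)-G(u)+C\|u-v\|^2 .
\]
Hence $\sup_{t\le1}\|u-v\|^2+\int_0^1G(u)\,dt=o(L^n)$. Together with \eqref{diss}, this proves the bounds on $G(u(1))$ and $\int W(u)$. The bound on $\la$ follows from $|W'(u)|^2\le CW(u)$, the bound on $|u|$ from comparison with constants, and the volume formula from conservation of mass. The last two estimates are the standard parabolic estimates for $u$ and for $f=\partial_tu$, which solves $\partial_tf=\Delta f-W''(u)f+|D|^{-1}\int_DW''(u)f$.
\end{proof}

\subsection{Radial Bubbles}

We identify radial functions with their profiles.

\begin{lemma}\label{linear}
There is $C$ with the following property. Let $r\ge C$ and let $V$ be continuous and radial, with $\|V-W''(q(|x|-r))\|_\infty\le1/C$. Then every bounded radial $\varphi$ and every $\mu\in\R$ satisfy
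\[
\|\varphi\|_\infty+|\mu|\le C\big(\|-\Delta\varphi+V\varphi-\mu\|_\infty+|\varphi(r)|\big).
\]
\end{lemma}

\begin{proof}
Otherwise there is a sequence with $r\to\infty$ for which the left side equals $1$, while $V-W''(q(|x|-r))$ and the bracket on the right tend to $0$. A subsequence of $\varphi(r+\cdot)$ converges locally to a bounded solution of $-\varphi''+W''(q)\varphi=\mu$ with $\varphi(0)=0$. Multiplying by $q'$ and integrating gives $\mu=0$. So the limit is a multiple of $q'$, and hence zero. Outside a layer of fixed width around $|x|=r$ we have $V\ge\kappa$. The maximum principle then gives $\varphi\to0$ uniformly, a contradiction.
\end{proof}

\begin{proposition}\label{bubbles}
For $r$ large there is a $C^1$ family $(U_r,\la_r)$ of radial solutions of $\Delta U_r=W'(U_r)-\la_r$ in $\R^n$ with $U_r(r)=0$ and $\|U_r-q(|x|-r)\|_\infty+|\la_r|\le C/r$. Let $a_r$ be the root of $W'=\la_r$ near $-1$, and set $w_r:=U_r-a_r$ and $\nu_r:=\sqrt{W''(a_r)}$. Then $w_r\to0$ at infinity, and
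\begin{gather}
0<-U_r'(s)\le Ce^{-\kappa|s-r|}\ \ (s>0),\qquad\|\partial_rU_r+U_r'\|_\infty+|\partial_r\la_r|\le Cr^{-2},\label{prof}\\
w_r(s)=(A+o(1))\Big(\frac rs\Big)^{\frac{n-1}2}e^{-\nu_r(s-r)},\qquad w_r'(s)=-(\nu_r+o(1))w_r(s),\label{tail}
\end{gather}
where $o(1)\to0$ as $\min\{r,s-r\}\to\infty$.
\end{proposition}

\begin{proof}
On bounded continuous radial functions, $-\Delta+V$ is a compact perturbation of the invertible operator $-\Delta+\max\{V,\kappa\}$. So the map $(\varphi,\mu)\mapsto(-\Delta\varphi+V\varphi-\mu,\varphi(r))$ has index zero, and by Lemma \ref{linear} its inverse is uniformly bounded. The function $q(|x|-r)$, made constant near the origin, solves the equation with $\la=0$ up to $O(1/r)$. The contraction principle and the implicit function theorem give the family.

For $x\neq0$ we have
\beq\label{Uprime}
(-\Delta+W''(U_r))U_r'=-(n-1)|x|^{-2}U_r' .
\eeq
Also $U'_r(0)=0$, and $U_r'<0$ on any layer of fixed width around $|x|=r$. The maximum principle on either side of the layer gives the first part of \eqref{prof}, and shows that $w_r$ decays. Next, $Z=\partial_rU_r$ solves $(-\Delta+W''(U_r))Z=\partial_r\la_r$ with $Z(r)=-U_r'(r)$. By \eqref{Uprime}, Lemma \ref{linear} applied to $Z+U_r'$, with $U'_r$ cut off near the origin, gives the second part.

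Finally, $y=s^{(n-1)/2}w_r$ is a decaying solution of $y''=(\nu_r^2+\pi_r)y$, with $|\pi_r|\le C(e^{-\kappa(s-r)}+s^{-2})$ for $s\ge r$. Thus $y$ and $-y'/\nu_r$ both equal $c_re^{-\nu_rs}(1+O(\int_s^\infty|\pi_r|))$. We evaluate at $s=r+s_0$ and let $r\to\infty$, then $s_0\to\infty$. This identifies $c_r$ and proves \eqref{tail}.
\end{proof}

The mass and the energy of a bubble with background volume $|D|$ are
\[
\MM_D(r):=a_r|D|+\int_{\R^n}w_r,\qquad\EE_D(r):=W(a_r)|D|+\int_{\R^n}\tfrac12|\nabla U_r|^2+W(U_r)-W(a_r).
\]
The function $\partial_rw_r$ decays exponentially for $|x|>r$ by the maximum principle, so we may differentiate under the integral sign. For $r$ comparable to $L$, \eqref{prof} and the equation give
\beq\label{ME}
\MM_D'=(2n\omega_n+o(1))r^{n-1},\qquad\EE_D'=\la_r\MM_D',\qquad\EE_D=(\sigma n\omega_n+o(1))r^{n-1}.
\eeq
Since $\MM_D(r)=2\omega_nr^n-|D|+o(L^n)$, equation \eqref{radius}, which reads $\MM_D(r_\e)=\int_Du$, has exactly one solution $r_\e\in[\rho L/2,2\rho L]$, and $\e r_\e\to\rho$.

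\section{Reflection Estimates and Formation of a Bubble}

In this section the assumptions of Theorem \ref{formation} are in force, with $x_0=0$. Put $\ell:=RL$, so that $B_{K\ell}\subset D$. The constant $K\ge40$ will be chosen in Subsection 3.2. Fix $\eta\in(0,\frac12)$ and let $\gamma:=\eta/(2K)$.

\subsection{The Reflection Defect}

We start with a barrier of the type introduced in \cite{FM}.

\begin{lemma}\label{front}
There are $\theta\in(0,\theta_0)$ and $s_0>0$ such that the following holds for $\e$ small. If $r\ge\ell$ and $u(t)\le-1+\theta$ outside $B_r$, then $u(t+\tau)\le-1+\theta$ outside $B_{r+\gamma\tau+2s_0}$, as long as this radius is less than $K\ell$.
\end{lemma}

\begin{proof}
For $\theta$ small we have $\gamma|q'|+W'(q+\theta)-W'(q)\ge2\kappa\theta$ on $\R$. Indeed, $W''\ge2\kappa$ near the wells, and $|q'|\ge c$ elsewhere. For $s_0$ large there is a nonincreasing $\tilde q$, as close to $q$ in $C^2$ as we wish, which equals $\pm1$ for $\mp s\ge s_0$. Since $\la=o(1)$ and $\tilde q'\le0$, the function $\tilde q(|x|-r-s_0-\gamma\tau)+\theta$ is a supersolution of \eqref{eq}. It is constant near $\partial D$, and it lies above $u(t)$ at $\tau=0$.
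\end{proof}

We say that $u$ is \emph{confined up to time $T$} if $u\le-1+\theta$ in $(D\setminus B_{9\ell})\times[0,T]$. Let $\alpha(t)$ solve $\alpha'=-W'(\alpha)+\la(t)$ with $\alpha(0)=-1$, so that $\alpha=-1+o(1)$. Let $\chi$ be a smooth radial cutoff between $B_{K\ell/2}$ and $B_{K\ell/2+1}$, and define
\[
\tilde u:=\alpha+\chi(u-\alpha)\ \text{ on }\R^n,\qquad z(t):=\frac{\int x(\tilde u-\alpha)\,dx}{\int(\tilde u-\alpha)\,dx},\qquad\delta:=e^{-\kappa(K/2-10)\ell}.
\]

\begin{lemma}\label{whole}
If $u$ is confined up to time $T$ and $\e$ is small, then for $K\ell/2\le t\le T$,
\begin{gather}
|\partial_t\tilde u-\Delta\tilde u+W'(\tilde u)-\la|\le\delta\ \text{ in }\R^n,\qquad|\tilde u-u|\le\delta\ \text{ in }D,\qquad\|\partial_t\tilde u\|_\infty\le\|\partial_tu\|_\infty+\delta,\label{wholeeq}\\
|\tilde u-\alpha|\le2e^{-\kappa(|x|-9\ell)}\ \text{ for }|x|\ge9\ell,\qquad\int(\tilde u-\alpha)\ge1,\qquad|z|\le10\ell .\label{wholetail}
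\end{gather}
\end{lemma}

\begin{proof}
In $D\setminus B_{9\ell}$ the function $u-\alpha$ solves $\partial_tf-\Delta f+Vf=0$ with $V\ge2\kappa$. Let $\zeta$ be nondecreasing, with $\zeta(s)=s-9\ell$ for $s\le K\ell-2$, $\zeta$ constant for $s\ge K\ell$, and $|\zeta'|,|\zeta''|\le1$. Comparison gives $|u-\alpha|\le e^{-2\kappa t}+e^{-\kappa\zeta(|x|)}$. This proves the first bound in \eqref{wholetail}. By interior estimates, $u-\alpha$ and its first derivatives in $x$ and $t$ are $o(\delta)$ on the support of $\nabla\chi$, and \eqref{wholeeq} follows. Finally, $\int(\tilde u-\alpha)=(2|E|+o(1))L^n$ and $\tilde u-\alpha\ge-o(1)$. With the tail bound, this gives $|z|\le(9+o(1))\ell$.
\end{proof}

For a unit vector $e$ and $s\in\R$, let $H:=\{x:x\cdot e>s\}$ and $x_e:=x\cdot e-s$. Let $x^\dagger$ be the reflection of $x$ across $\partial H$. We set
\[
\varphi(x,t):=\tilde u(x^\dagger,t)-\tilde u(x,t),\qquad\NN_{e,s}(t):=\sup_H\varphi^-(\cdot,t),
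\]
and call $\NN_{e,s}$ the \emph{reflection defect}. It is Lipschitz in $s$, uniformly in $\e$. In the time range of Lemma \ref{whole},
\beq\label{phieq}
|\partial_t\varphi-\Delta\varphi+V\varphi|\le2\delta\ \text{ in }H,\qquad\varphi=0\ \text{ on }\partial H,\qquad|V|\le\Lambda .
\eeq
If $\varphi(x)<0$ and $\tilde u(x)\le-1+\theta$, then $\tilde u(x)$ and $\tilde u(x^\dagger)$ are both near $-1$, so $V(x)\ge2\kappa$. Hence
\beq\label{damp}
(\partial_t-\Delta+2\kappa)\varphi^-\le2\delta\qquad\text{in any open subset of $H$ on which }\tilde u\le-1+\theta .
\eeq
A change of variables gives the identity
\beq\label{moment}
\int_Hx_e\varphi\,dx=(s-z\cdot e)\int_{\R^n}(\tilde u-\alpha)\,dx .
\eeq
Thus $\varphi$ must be positive somewhere whenever the plane lies beyond the center of mass. The next lemma uses this positivity to absorb all the errors.

\begin{lemma}\label{contract}
For each $b\ge1$ there is $\Theta(b)\ge b+1$, depending only on $b$, $n$ and $W$, such that the following holds for $\e$ small. Let $t\ge K\ell/2$, let $u$ be confined up to time $t+\ell$, and let $e^\ell\delta\le\vartheta\le e^{-\Theta(b)\ell}$. Then
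\[
\NN_{e,s}(t)\le\vartheta\quad\text{and}\quad s\ge z(t)\cdot e+e^{-b\ell}\qquad\Longrightarrow\qquad\NN_{e,s}(t+\ell)\le\vartheta/2 .
\]
\end{lemma}

\begin{proof}
If $s\ge9\ell$, then \eqref{damp} holds in all of $H$, and $\NN_{e,s}(t+\ell)\le e^{-2\kappa\ell}\vartheta+\delta/\kappa\le\vartheta/2$. So we may assume $|s|\le10\ell$. Define
\[
m:=29+(b+\Lambda+1)/\kappa,\qquad\Theta(b):=2\Lambda+m^2+b+2 .
\]

\step1 We show that $\varphi(t+\ell)\ge0$ in $H\cap B_{m\ell}$. Since $|y^\dagger|\ge|y|-20\ell$, \eqref{wholetail} gives $|\varphi(y)|\le4e^{-\kappa(|y|-29\ell)}$ for $|y|\ge m\ell$. By \eqref{moment},
\[
\int_{H\cap B_{m\ell}}y_e\,\varphi^+(y,t)\,dy\ge\tfrac12e^{-b\ell}.
\]
Let $P_\tau$ be the Dirichlet heat semigroup of $H$. Then $P_\tau1(x)\le x_e/\sqrt\tau$. For $x,y\in H\cap B_{m\ell}$, the kernel of $P_\ell$ satisfies
\[
(4\pi\ell)^{-n/2}e^{-|x-y|^2/4\ell}\big(1-e^{-x_ey_e/\ell}\big)\ge x_ey_e\,e^{-(m^2+1)\ell}.
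\]
By \eqref{phieq} and comparison, at points $x\in H\cap B_{m\ell}$,
\begin{align*}
\varphi(t+\ell)&\ge e^{-\Lambda\ell}P_\ell\varphi^+(t)-e^{\Lambda\ell}\Big(P_\ell\varphi^-(t)+2\delta\int_0^\ell P_\tau1\,d\tau\Big)\\
&\ge x_e\Big(\tfrac12e^{-(\Lambda+m^2+1+b)\ell}-2e^{\Lambda\ell}\vartheta\Big)\ge0 .
\end{align*}

\step2 By \eqref{phieq}, $\varphi^-\le2e^{\Lambda\ell}\vartheta$ in $H\times[t,t+\ell]$. Applying \eqref{damp} in $H\setminus \overline B_{9\ell}$, we get
\[
\varphi^-(x,t+\ell)\le e^{-2\kappa\ell}\vartheta+\delta/\kappa+2\vartheta e^{\Lambda\ell}e^{-\kappa(|x|-9\ell)} .
\]
For $|x|\ge m\ell$ the right side is at most $\vartheta/2$.
\end{proof}

\subsection{Convergence to a Single Bubble}

\begin{proof}[Proof of Theorem \ref{formation}]
Let $b:=2\Theta(1)+4$ and $K_0:=b$. Choose $K\geq\max\{40,2+b/\nu_0\}$ so large that $\kappa(K/2-10)\ge\Theta(b)+1$. These constants depend only on $n$ and $W$. With $\vartheta_1:=e^{-\Theta(1)\ell}$ and $\vartheta_2:=e^{-\Theta(b)\ell}$ we have $e^\ell\delta\le\vartheta_2\le\vartheta_1$.

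\step1 (Confinement.) Set $J:=\lfloor e^{(b-1)\ell}\rfloor$ and, for $0\le j\le J$,
\[
t_j:=(K+j)\ell,\qquad s_j:=(1+\eta)\ell+2je^{-b\ell}\le2\ell .
\]
We claim that $u$ is confined up to time $t_j$, and that
\beq\label{ind}
\NN_{e,s}(t_j)\le\vartheta_2\qquad\text{for all $e$ and all }s\ge s_j .
\eeq
By Lemma \ref{front}, $u\le-1+\theta$ outside $B_{(1+\eta)\ell}$ for $t\le t_0$. So for $s\ge(1+\eta)\ell$, \eqref{damp} holds in $H\times[t_0/2,t_0]$. It gives $\NN_{e,s}(t_0)\le3e^{-\kappa K\ell}+\delta/\kappa\le\vartheta_2$, which is the case $j=0$.

Assume the claim for some $j<J$. Suppose that $u(x,t_j)>-1+\theta$ at a point with $|x|\ge6\ell$. For $y\in B_{2\ell}$, the plane bisecting $x$ and $y$ has parameter
\[
s=\frac{|x|^2-|y|^2}{2|x-y|}\ge\frac{|x|-|y|}2\ge s_j .
\]
By \eqref{ind}, $u(y,t_j)>-1+\theta/2$ for all $y\in B_{2\ell}$. This contradicts Lemma \ref{apriori}, because $|E|L^n\le|B_\ell|$. Hence $u(t_j)\le-1+\theta$ outside $B_{6\ell}$, and Lemma \ref{front} shows that $u$ is confined up to time $t_{j+1}$. Moreover, \eqref{moment} and \eqref{ind} with $s=s_j$ give
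\beq\label{center}
z(t_j)\cdot e\le s_j+C\ell^{n+1}\vartheta_2\le s_j+e^{-b\ell}\qquad\text{for all }e .
\eeq
So Lemma \ref{contract} applies to every $s\ge s_{j+1}$, and the claim holds for $j+1$.

\step2 (Symmetry.) By \eqref{diss} and Lemma \ref{apriori}, there is $j<J$ such that
\[
\int_{t_j-1}^{t_{j+1}}\|\partial_tu\|^2\,dt\le 2G(u(1))/J\le e^{-(b-2)\ell}.
\]
Put $t_*:=t_j\le e^{b\ell}$ and $z:=z(t_*)$. By \eqref{ut} and \eqref{wholeeq},
\beq\label{still}
\|\partial_t\tilde u\|_\infty\le Ce^{-\ell}\vartheta_1\qquad\text{on }[t_*,t_*+\ell].
\eeq
If $s\ge z\cdot e+e^{-\ell}$ and $\NN_{e,s}(t_*)\le\vartheta_1$, then Lemma \ref{contract} with exponent $1$ and \eqref{still} give
\[
\NN_{e,s}(t_*)\le\NN_{e,s}(t_*+\ell)+C\ell e^{-\ell}\vartheta_1\le\tfrac34\vartheta_1 .
\]
By \eqref{ind} we have $\NN_{e,s}(t_*)\le\vartheta_1$ for large $s$. By continuity in $s$, the same bound therefore holds for all $s\ge z\cdot e+e^{-\ell}$. The Lipschitz bound then gives $\NN_{e,s}(t_*)\le Ce^{-\ell}$ for all $s\ge z\cdot e$. Using bisecting planes, we conclude that
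\beq\label{mono}
\tilde u(y,t_*)\ge\tilde u(x,t_*)-Ce^{-\ell}\qquad\text{whenever }|y-z|\le|x-z| .
\eeq

\step3 (Identification.) Let $v$ be the spherical average of $\tilde u(t_*)$ about $z$. By \eqref{mono}, $v$ is nonincreasing up to an error $Ce^{-\ell}$, and $|\tilde u(t_*)-v|\le Ce^{-\ell}$. By \eqref{wholeeq} and \eqref{still},
\[
|-\Delta v+W'(v)-\la(t_*)|\le Ce^{-\ell}\qquad\text{in }\R^n .
\]
Fix a value in $(-1,1)$ at which $W'\ne0$. By Lemma \ref{apriori}, $v$ takes this value at a radius $r'=(\rho+o(1))L$. Any local limit of $v(r'+\cdot)$ is a bounded, nonincreasing, nonconstant solution of $v''=W'(v)$. It connects two zeros of $W'$ with the same value of $W$, so it is a translate of $q$. The convergence is uniform, since $v$ is almost monotone and $|v|\le1+o(1)$.

Hence there is $r=r'+O(1)$ with $v(r)=0$ and $\|v-U_r\|_\infty=o(1)$. Apply Lemma \ref{linear} with
\[
\varphi=v-U_r,\qquad\mu=\la(t_*)-\la_r,\qquad V=\int_0^1W''(U_r+\tau\varphi)\,d\tau .
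\]
We obtain $\|u(t_*)-U_r(\cdot-z)\|_{L^\infty(D)}\le Ce^{-\ell}$. Integration over $D$ gives $|\MM_D(r)-\MM_D(r_\e)|\le CL^ne^{-\ell}$, so $|r-r_\e|\le CLe^{-\ell}$ by \eqref{ME}. By \eqref{prof}, $u(t_*)$ is then within $e^{-\ell/2}$ of $U_{r_\e}(\cdot-z)$. Finally, $|z|\le(1+2\eta)\ell$ by \eqref{center}. We take $t_\e=t_*$ and $x_\e=\e z$, and let $\eta\to0$ by a diagonal argument.
\end{proof}

\section{Slow Motion Toward the Boundary}

From now on $r:=r_\e$ and $\la_*:=\la_r$, and we drop the index $r$ from $U,w,a,\nu$. In this section $U$ and $w$ are centered at a point $\xi\in D$. We put
\[
g:=\dist(\xi,\partial D)-r,\qquad\delta:=e^{-\nu g},
\]
and consider only those $\xi$ for which $\delta\le L^{-N_0}$, where $N_0=N_0(n,W)$ is large. We write $X\lesssim Y$, or $X=O^*(Y)$, if $|X|\le L^CY$ for $\e$ small, with $C$ depending only on $n$.

\subsection{The Approximate Solution}

Let $h$ solve
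\[
\Delta h=\nu^2h\ \text{ in }D,\qquad\partial_\nn h=-\partial_\nn w\ \text{ on }\partial D .
\]
By \eqref{tail} and the equation for $U$, the boundary datum and its first two derivatives in $\xi$ are $O(\delta)$. Let $\tilde d$ be the distance to $\partial D$, truncated smoothly at height $cL$. Comparison with $C\delta e^{-\nu\tilde d/2}$ gives $|h|\le C\delta$. Comparison with radial solutions on inscribed balls then gives
\beq\label{hbound}
|h|+|\partial_\xi h|+|\partial_\xi^2h|\le C\delta e^{-\nu\dist(x,\partial D)/2}.
\eeq
Define $v^\xi:=U+h+c^\xi$, where the constant $c^\xi$ is such that $\int_Dv^\xi=\int_Du$. We have $\nu^2\int_Dh=-\int_{\partial D}\partial_\nn w=\int_{\R^n\setminus D}\Delta w$. By \eqref{radius},
\[
|D|\,c^\xi=\int_{\R^n\setminus D}(w-\nu^{-2}\Delta w)=-\nu^{-2}\int_{\R^n\setminus D}\big(W'(a+w)-W'(a)-\nu^2w\big).
\]
So $c^\xi$ and its first two derivatives are $O^*(\delta^2)$. Set
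\[
\RR:=\Delta v^\xi-W'(v^\xi)+\la_*,\qquad\LL:=-\Delta+W''(v^\xi),\qquad Z_i:=\partial_{\xi_i}v^\xi .
\]
The functions $Z_i$ have mean zero and satisfy the Neumann condition. Since $\partial_iU$ solves the linearized equation,
\beq\label{Z}
Z_i=-\partial_iU+O^*(\delta),\qquad\LL Z_i\lesssim\delta,\qquad\langle Z_i,Z_j\rangle=\sigma\omega_nr^{n-1}(\delta_{ij}+o(1)).
\eeq
Also $\RR=(\nu^2-W''(U))h+O^*(\delta^2)$. We use \eqref{hbound} together with
\[
|\nu^2-W''(U)|+|\nabla U|\le Ce^{-\nu(|x-\xi|-r)^+},\qquad\dist(x,\partial D)+(|x-\xi|-r)^+\ge g,
\]
to obtain the pointwise bounds
\beq\label{res}
\RR\lesssim\delta^{3/2},\qquad h^2|\nabla U|\lesssim\delta^3 .
\eeq

\begin{lemma}\label{force}
Let $I:=\int_{\partial D}w^2$. Then $I\ge c\delta^2$ and, uniformly in $\xi$,
\[
\langle\RR,Z_i\rangle=2\nu^2\int_{\partial D}w^2\nn_i+o(I).
\]
\end{lemma}

\begin{proof}
The lower bound on $I$ follows from \eqref{tail}, by integrating over a unit neighborhood of a nearest boundary point. With $\phi:=h+c^\xi$ we have $\RR=\Delta\phi-W''(U)\phi+O(\phi^2)$. By \eqref{Z}, \eqref{res} and Green's formula,
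\beq\label{green}
\langle\RR,Z_i\rangle=\int_{\partial D}\big(\partial_\nn w\,\partial_iw+h\,\partial_\nn\partial_iw\big)+O^*(\delta^{5/2}),
\eeq
and the error is $o(I)$ for $N_0$ large.

Let $\omega:=(x-\xi)/|x-\xi|$. On $\partial D$, \eqref{tail} and the equation give $\nabla w=-(\nu+o(1))w\,\omega$ and $\nabla^2w=(\nu^2\omega\otimes\omega+o(1))w$. The points with $|x-\xi|>r+g+\sqrt L$ contribute $o(I)$ to $I$. At any other point $x\in\partial D$, the exterior tangent ball of radius $cL$ is disjoint from $B_{r+g}(\xi)$, which forces $\omega\cdot\nn\ge1-CL^{-1/2}$. Therefore, in $L^2(\partial D)$,
\beq\label{normal}
\nabla w=-\nu w\,\nn+o(\sqrt I),\qquad\partial_\nn\partial_iw=\nu^2w\,\nn_i+o(\sqrt I).
\eeq

It remains to show that $h=w+o(\sqrt I)$ in $L^2(\partial D)$. Let $h_0(x):=w(\pi(x))e^{-\nu\dist(x,\partial D)}$, cut off smoothly at distance $cL$, where $\pi$ is the projection onto $\partial D$. By \eqref{normal}, the tangential part of $\nabla h_0$ is $o(\sqrt I)$ in $L^2(D)$. The Laplacian of the distance function is $O(1/L)$ on the support of $h_0$. Integrating the normal part by parts, we find for every $\zeta\in H^1(D)$ that
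\[
\int_D\nabla(h_0-h)\cdot\nabla\zeta+\nu^2(h_0-h)\zeta=\int_{\partial D}(\nu w+\partial_\nn w)\zeta+o(\sqrt I)\|\zeta\|_{H^1}=o(\sqrt I)\|\zeta\|_{H^1}.
\]
Take $\zeta=h_0-h$ and use the trace inequality. The lemma now follows from \eqref{green} and \eqref{normal}.
\end{proof}

Spectral estimates of the following kind go back to \cite{AF,ABF}; see also \cite{BMR}.

\begin{lemma}\label{gap}
If $\psi\in H^1(D)$ has mean zero and $\langle\psi,Z_i\rangle=0$ for all $i$, then
\[
\int_D|\nabla\psi|^2+W''(v^\xi)\psi^2\ge cL^{-2}\|\psi\|^2 .
\]
\end{lemma}

\begin{proof}
Since $v^\xi-U\lesssim\delta$, we may replace $v^\xi$ by $U$. Let $\varrho:=4\kappa^{-1}\log L$. The shell $\Sigma:=\{||x-\xi|-r|<\varrho\}$ lies in $D$ for $N_0$ large, and $W''(U)\ge2\kappa$ outside it. On $(r-\varrho,r+\varrho)$, with all norms weighted by $s^{n-1}$, consider the form
\[
Q(f):=\int\Big((f')^2+\Big(\frac{n-1}{s^2}+W''(U)\Big)f^2\Big)s^{n-1}\,ds .
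\]
The operator $-\partial_s^2+W''(q)$ on $\R$ is nonnegative, and $0$ is a simple isolated eigenvalue with eigenfunction $q'$. By compactness, $Q(f)\ge c\|f\|_{H^1}^2$ for $f\perp U'$. By \eqref{Uprime}, $Q(U',f)$ consists of boundary terms only, and these are $O(L^{-4})\|U'\|\|f\|_{H^1}$. Hence
\beq\label{Q}
Q(\beta U'+f)\ge c\|f\|^2-CL^{-4}\|\beta U'\|^2\qquad\text{for }\beta\in\R,\ f\perp U' .
\eeq

Expand $\psi$ on $\Sigma$ in spherical harmonics. A component $\beta U'+f$ of degree $k$ contributes $Q$ plus the potential $(k(k+n-2)-(n-1))s^{-2}$.
\begin{itemize}
\item For $k\ge2$ this potential is at least $cL^{-2}$, and \eqref{Q} suffices.
\item For $k=1$ it vanishes. Orthogonality to $Z_i$, with \eqref{prof} and \eqref{Z}, gives $\|\beta U'\|\le CL^{-4}\|\psi\|$, and \eqref{Q} again suffices.
\item For $k=0$ it is at least $-CL^{-2}$. Put $Y:=\|f\|^2+\|\psi\|^2_{L^2(D\setminus\Sigma)}$. The mean zero condition and the Cauchy--Schwarz inequality give $\|\beta U'\|^2\le CLY$. So this component and the region $D\setminus\Sigma$ together contribute at least $(c-C/L)Y$, which is at least $cL^{-1}$ times their squared norm.
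\end{itemize}
Adding the contributions proves the lemma.
\end{proof}

\subsection{The Law of Motion}

\begin{proof}[Proof of Theorem \ref{drift}]
We take $N:=2N_0$.

\step1 (Stability.) By \eqref{close}, \eqref{Z} and the implicit function theorem, near $t=t_\e$ we can write
\[
u=v^{\xi(t)}+\psi,\qquad\langle\psi,Z_i\rangle=0,
\]
with $\xi(t_\e)=Lx_\e+o(1)$ and $\|\psi(t_\e)\|=o(L^{-N_0})$. The decomposition continues as long as $\|\psi\|\le L^{-N_0}$ and $\delta\le L^{-N_0}$. In this regime $\|\psi\|_\infty\le C\|\psi\|^{2/(n+2)}\le L^{-3}$, because $\nabla\psi$ is bounded. The function $\psi$ has mean zero, satisfies the Neumann condition, and solves
\[
\partial_t\psi+\dot\xi\cdot Z=\RR-\LL\psi+O(\psi^2)+\la-\la_* .
\]
Test with $Z_i$, using $\langle\partial_t\psi,Z_i\rangle=-\dot\xi\cdot\langle\psi,\partial_\xi Z_i\rangle$. This gives
\beq\label{xi}
\sigma\omega_nr^{n-1}(\mathrm{Id}+o(1))\dot\xi=\langle\RR,Z\rangle+O^*(\delta\|\psi\|+\|\psi\|^2).
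\eeq
In particular $|\dot\xi|\le L^{-5}$, and so $|\dot\delta|\le CL^{-5}\delta$. Testing with $\psi$ and using Lemma \ref{gap} and \eqref{res}, we get
\[
\frac d{dt}\|\psi\|\le-cL^{-2}\|\psi\|+O^*(\delta^{3/2}),\quad\text{hence}\quad\|\psi(t)\|\le e^{-c(t-t_\e)/L^2}\|\psi(t_\e)\|+O^*(\delta(t)^{3/2}).
\]
So $\|\psi\|$ stays below $L^{-N_0}$, and the decomposition holds until the first time $t_\e^*$ at which $\delta=L^{-N_0}$. We set $X_\e:=\e\xi$.

Up to time $t_\e+L^4$ the point $\xi$ moves by $o(1)$. After that time $\|\psi\|\lesssim\delta^{3/2}$, since $\delta\ge e^{-CL}$. Then \eqref{xi} and Lemma \ref{force} give
\beq\label{general}
\dot\xi=\frac{2\nu^2}{\sigma\omega_nr^{n-1}}\Big(\int_{\partial D}w^2\nn+o(I)\Big).
\eeq
So far we have not used that $x_*$ is regular.

\step2 (Integration.) The segment $[x_*,x^*]$ has a compact neighborhood of regular points, on which $p$ is $C^1$ and $\nabla d=-\nn(p)$. Suppose that $X_\e$ lies in it, and write $d=d(X_\e)$. In principal coordinates $y$ on $\partial D$ around $Lp(X_\e)$,
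\[
|x-\xi|=Ld+\frac1{2Ld}\sum_i(1-k_id)y_i^2+o(|y|^2/L)\qquad\text{as }|y|/L\to0 .
\]
By \eqref{tail} and Laplace's method, $\int_{\partial D}w^2\nn=(\nn(p(X_\e))+o(1))I$, and
\[
I=(A^2+o(1))\,r^{n-1}\Big(\frac\pi{\nu Ld}\Big)^{\frac{n-1}2}\prod_i(1-k_id)^{-\frac12}\,e^{-2\nu g}.
\]
Substituting into \eqref{general} gives \eqref{ward}, and in particular $\dot g=-(1+o(1))S_\e(X_\e)$.

Parametrized by $-d$, the curve $X_\e$ has velocity $\nn(p(X_\e))+o(1)$. The integral curves of $\nn\circ p$ are segments. By Gronwall's lemma, $X_\e$ stays in the neighborhood up to time $t^*_\e$ and converges to $[x_*,x^*]$. Finally,
\[
t_\e^*-t_\e=L^4+(1+o(1))\int\frac{dg}{S_\e}=\frac{1+o(1)}{2\nu_0S_\e(x_\e)} .
\]
Indeed, the integral is concentrated where $g$ is within $\sqrt L$ of its initial value, and there the factor in front of the exponential in \eqref{speed} changes only by a factor $1+o(1)$.
\end{proof}

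\begin{remark}
Suppose that the initial datum itself is within $\e^{N+1}$ of $\UU_{\e,x_\e}$ in $L^\infty$. Then Gronwall's lemma for $\|u-v^{Lx_\e}\|_\infty$ gives \eqref{close} with $t_\e=1$. In this case no smallness of the bubble is needed.
\end{remark}

\section{Energy Estimates and Attachment to the Boundary}

We keep the assumptions of Theorem \ref{drift}. The closure of $B=B_\rho(x^*)$ meets $\partial\Omega$ only at $p_*:=p(x_*)$, and $u_\e(t_\e^*)\to u_B$ in $L^1(\Omega)$. Our main quantity is the gain in energy relative to a free bubble,
\[
Y(t):=\EE_D(r)-G(u(t)),\qquad\dot Y=\|\partial_tu\|^2 .
\]

\subsection{Two Energy Bounds}

\begin{lemma}\label{gain}
There is $N_1$ such that $Y(t)\ge L^{-N_1}$ for all $t\ge t_\e^*$ and $\e$ small.
\end{lemma}

\begin{proof}
At time $t_\e+L^4$ we have $\|\psi\|+\delta\le e^{-cL}$. By \eqref{ut} and the equation, $\|\Delta\psi\|\lesssim1$, so $\|\nabla\psi\|^2\le\|\psi\|\|\Delta\psi\|\le e^{-cL}$. Hence $Y\ge-e^{-cL}$ at that time. Next, $\langle\partial_tu,Z\rangle$ equals the left side of \eqref{xi}, so $\|\partial_tu\|\ge c|\dot\xi|$. While $g$ decreases through its last unit interval before $t^*_\e$, \eqref{ward} gives $|\dot\xi|\ge L^{-2N_0-n}$. In that period $Y$ increases by at least $cL^{-2N_0-n}$.
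\end{proof}

For functions $f$ on a set $S$, define
\[
F(f):=W(a+f)-W(a)-\la_*f,\qquad \mathbf e(f):=\tfrac12|\nabla f|^2+F(f),\qquad J(f;S):=\int_S\mathbf e(f).
\]
Let $M:=\int_{\R^n}w$ and $J_*:=J(w;\R^n)$. By \eqref{radius},
\beq\label{YJ}
\int_D(u-a)=M,\qquad Y=J_*-J(u-a;D).
\eeq
We need to know that the bubble is almost a minimizer in the whole space. This follows from Theorem \ref{formation}.

\begin{lemma}\label{minimal}
Let $f=f_\e\in H^1(\R^n)$ be supported in $B_{CL}$. Suppose that $|a+f|\le1+o(1)$ and that $a+f(L\,\cdot)\to u_B$ in $L^1_{\rm loc}(\R^n)$. Then
\[
J(f;\R^n)\ge J_*-CL^{-n-1}\Big(\int f-M\Big)^2-e^{-cL}.
\]
\end{lemma}

\begin{proof}
Take $R$ so large that $B_R$ contains $B$ and the supports of $f(L\,\cdot)$. Apply Theorem \ref{formation} in the domain $B_{KR}$, that is, in $D':=B_{KRL}$, to the datum $a+f$. At some time the solution equals $U_{r'}(\cdot-z)+\phi$, where $\|\phi\|_\infty\le e^{-cL}$ and $\MM_{D'}(r')=a|D'|+\int f$. Expand the energy about $U_{r'}(\cdot-z)$, discard $\frac12\int|\nabla\phi|^2$, and integrate the linear term by parts. This shows that the energy at that time is at least $\EE_{D'}(r')-e^{-cL}$. The initial energy is no smaller, so
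\[
J(f;\R^n)\ge j(r')-e^{-cL},\qquad j(s):=\EE_{D'}(s)-\la_*\big(\MM_{D'}(s)-a|D'|\big)-W(a)|D'| .
\]
We have $j(r)=J_*$. By \eqref{prof} and \eqref{ME}, $j'(s)=(\la_s-\la_*)\MM_{D'}'(s)=O(L^{n-3}|s-r|)$, and $|\int f-M|=|\MM_{D'}(r')-\MM_{D'}(r)|\ge cL^{n-1}|r'-r|$. The lemma follows.
\end{proof}

\subsection{A \L ojasiewicz Inequality at the Tangent Ball}

Let $\Phi(y):=\min\{y,y^{(n-2)/(n-1)}\}$ for $y>0$, and let $\Xi(s):=\int_{-1}^s\sqrt{2W}$.

\begin{proposition}\label{loj}
There are $\eta,c>0$ such that, for $\e$ small,
\[
L^{\frac{n-1}2}\|\partial_tu(t)\|\ge c\,\Phi(Y(t))
\]
at every time $t\ge t_\e^*$ at which $\|u_\e(t)-u_B\|_{L^1(\Omega)}\le\eta$.
\end{proposition}

\begin{proof}
Suppose not. Then along a sequence $\e\to0^+$ there are times $t\ge t_\e^*$ at which $u_\e(t)\to u_B$ in $L^1(\Omega)$ and
\beq\label{contra}
\DD:=L^{\frac{n-1}2}\|\partial_tu\|=o(\Phi(Y)).
\eeq
We work at these times, with $f:=u-a$. By Lemma \ref{gain} and \eqref{ME}, $G_\e[u_\e]\le\sigma P(B)+o(1)$ and $Y\le CL^{n-1}$. In particular $\DD\le L^{n-2}$.

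Let $a+b$ be the root of $W'=\la_*$ near $1$. Put $\Pi:=\min\{f^2,(f-b)^2\}$, and let $\mathbf 1$ be the indicator function of $\{f\ge1\}$. Since $|\la_*|\le C\e$,
\beq\label{F}
c\Pi-C\e\mathbf1\le F(f)\le C\Pi+C\e\mathbf1,\qquad|F'(f)|^2\le C\Pi,\qquad f^2\le C(\Pi+\mathbf1).
\eeq
Also $F(s)\le Cs^2$ for bounded $s$. For a subset $S$ of $D$ or of $\partial D$, write
\[
H(S):=\int_S|\nabla f|^2+\Pi,\qquad V(S):=\int_S\mathbf1,
\]
with volume or surface measure, respectively. Then $H(D)\le CL^{n-1}$. The function $\Psi:=\min\{1,(2f-1)^+\}$ satisfies
\beq\label{Psi}
|\nabla\Psi|\le C(|\nabla f|^2+\Pi),\qquad\mathbf1\le\Psi\le C(\Pi+\mathbf1).
\eeq

\step1 (The trace.) Set
\[
\Gamma:=H(\partial D),\qquad\BB:=\int_{\partial D}|\nabla f|^2+f^2\le C(\Gamma+V(\partial D)).
\]
We have $\Xi(u_\e)\to\sigma\chi_B$ in $L^1(\Omega)$ and $\int_\Omega|\nabla\Xi(u_\e)|\le G_\e[u_\e]\le\sigma P(B;\Omega)+o(1)$. By lower semicontinuity and (b), the traces of $\Xi(u_\e)$ tend to zero. So $\{f\ge\frac12\}\cap\partial D$ has area $o(L^{n-1})$. Applying (c) to $\Psi$ on each component of $\partial D$, we find that $V(\partial D)=0$ or $V(\partial D)^{(n-2)/(n-1)}\le C\Gamma$. Consequently,
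\beq\label{trace}
\e V(\partial D)=o(\Gamma),\qquad\e\BB=o(\Gamma),\qquad\Phi(\BB)\le C\Gamma .
\eeq

\step2 (The trace controls the gain and the far field.) Fix $\gamma>0$ so small that $\nn\cdot\nn(p_*)\ge\frac12$ on $\partial\Omega\cap B_{\rho+3\gamma}(x^*)$. Let $A_s:=D\setminus \overline B_s(Lx^*)$ and $\mathcal A:=A_{(\rho+2\gamma)L}$. We claim that
\beq\label{far}
Y+H(\mathcal A)+\e V(\mathcal A)\le C\BB .
\eeq
For $(\rho+\gamma)L\le s\le(\rho+2\gamma)L$, put
\[
y(s):=H(A_s)+V(A_s),\qquad\iota(s):=y(s)-y(s+1).
\]
By the $L^1$ convergence, $y(s)=o(L^n)$. Let $\chi$ be a cutoff between the balls of radii $s$ and $s+1$ around $Lx^*$. By (c) for $(1-\chi)\Psi$ and by \eqref{Psi},
\beq\label{iso}
V(A_{s+1})^{\frac{n-1}n}\le C(H(A_s)+\iota(s)),\qquad\text{so}\qquad\e V(A_s)=o(H(A_s)+\iota(s)).
\eeq

Let $\tilde f:=\chi f$ in $D$, and $\tilde f(x):=(\chi f)(\pi(x))(1-\dist(x,D))^+$ outside $D$, where $\pi$ is the projection onto $\partial D$. Then $J(\tilde f;\R^n\setminus D)\le C\BB$. By \eqref{F},
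\[
J(f;D)-J(\tilde f;D)\ge cH(A_s)-C\e V(A_s)-C\iota(s).
\]
By \eqref{YJ} and the Cauchy--Schwarz inequality,
\[
L^{-n-1}\Big(\int\tilde f-M\Big)^2\le CL^{-n-1}\Big(\int_{A_s}|f|+\int_{\partial D}|f|\Big)^2\le C\e\big(H(A_s)+V(A_s)+\BB\big).
\]
Apply Lemma \ref{minimal} to $\tilde f$. Using \eqref{YJ} and \eqref{iso}, and absorbing $e^{-cL}$ into $Y\ge L^{-N_1}$, we obtain
\beq\label{fill}
Y+H(A_s)\le C_1(\BB+\iota(s)).
\eeq

If $\iota(s)\le\BB+Y/(2C_1)$ for some $s$, then \eqref{fill} and \eqref{iso} give \eqref{far}. Otherwise, for every $s$ in the range we have $\iota(s)\ge cL^{-N_1}$ and $\iota(s)\ge\BB$. Then \eqref{fill} and \eqref{iso} give
\[
y(s)\ge y(s+1)+c\min\big\{y(s+1),\,y(s+1)^{\frac{n-1}n}\big\}.
\]
Decrease $s$ in unit steps from $(\rho+2\gamma)L$. After $O(\log L)$ steps $y\ge1$, and from then on $y^{1/n}$ grows by a fixed amount at each step. So $y\ge cL^n$ at the inner end of the range. This contradicts $y=o(L^n)$, and \eqref{far} is proved.

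\step3 (The multiplier.) With $\mu:=\la(t)-\la_*$, the equation reads $\partial_tu=\Delta f-F'(f)+\mu$. For $\mathbf X\in C^1(\overline\Omega;\R^n)$ put $X(x):=\mathbf X(\e x)$. Multiplying by $X\cdot\nabla f$ and using the Neumann condition gives
\beq\label{stress}
\int_{\partial D}(\mathbf e-\mu f)X\cdot\nn=\int_D\big((\mathbf e-\mu f)\dv X-\nabla f\cdot\nabla X\nabla f\big)-\int_D\partial_tu\,X\cdot\nabla f ,
\eeq
where $\mathbf e=\mathbf e(f)$. The last integral is $O(\DD)$.

First, as in \cite{LuM}, take $\mathbf X$ with compact support in $\Omega$ and $\int_B\dv\mathbf X\ne0$. Then $|\int_Df\dv X|\ge cL^{n-1}$, and the other terms in \eqref{stress} are $O(L^{n-2})$. Second, test the equation with $\zeta(\e x)$, where $\zeta\ge0$ is a fixed nonzero smooth function with compact support in $\Omega\setminus\overline B_{\rho+2\gamma}(x^*)$, and use \eqref{F} and \eqref{far}. These two tests give
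\beq\label{mu}
|\mu|\le C\e,\qquad\mu^2L^n\le C\big(\|\partial_tu\|^2+H(\mathcal A)\big)\le C\big(\|\partial_tu\|^2+\BB\big).
\eeq

\step4 (The dissipation controls the trace.) By the choice of $\gamma$, there is a field $\mathbf X$ which equals $\nn(p_*)$ in $\Omega\cap B_{\rho+2\gamma}(x^*)$ and satisfies $\mathbf X\cdot\nn\ge\frac12$ on all of $\partial\Omega$. Then $\nabla X=O(\e)$, and it vanishes outside $\mathcal A$. By \eqref{F} and \eqref{mu}, for any fixed $\varsigma>0$,
\[
|\mu f|\le\varsigma\Pi+C_\varsigma\mu^2+C\e\mathbf1 .
\]
With $\varsigma$ small, \eqref{stress} gives
\[
c\Gamma\le C\DD+C\e V(\partial D)+C\e\big(H(\mathcal A)+\e V(\mathcal A)+\mu^2L^n\big).
\]
By \eqref{trace}, \eqref{far} and \eqref{mu}, the right side is at most $C\DD+o(\Gamma)+C\e\|\partial_tu\|^2$. Since $\DD\le L^{n-2}$, we have $\e\|\partial_tu\|^2\le\DD$. Hence $\Gamma\le C\DD$. By \eqref{far} and \eqref{trace},
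\[
\Phi(Y)\le C\Phi(\BB)\le C\Gamma\le C\DD,
\]
which contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{attach}]
By (a), $G_\e[u_\e(t_\e^*)]\ge\sigma P(B)-o(1)$. So $\tau_\e(\beta)>t_\e^*$ for $\e$ small. By \eqref{ME}, $Y\le(\beta+o(1))L^{n-1}$ on $[t_\e^*,\tau_\e(\beta))$. As long as $u_\e$ stays within distance $\eta$ of $u_B$, Proposition \ref{loj} gives
\[
\|\partial_t\Xi(u)\|_{L^1(D)}\le\Big(2\int_DW(u)\Big)^{\frac12}\|\partial_tu\|\le CL^{\frac{n-1}2}\|\partial_tu\|\le CL^{n-1}\frac{\dot Y}{\Phi(Y)} .
\]
We integrate, using Lemma \ref{gain}, and return to the original variables:
\[
\|\Xi(u_\e(t))-\Xi(u_\e(t_\e^*))\|_{L^1(\Omega)}\le C\e\int_{L^{-N_1}}^{Y(t)}\frac{dy}{\Phi(y)}\le C\e\log L+C\e Y(t)^{\frac1{n-1}}\le C\beta^{\frac1{n-1}}+o(1).
\]
Pointwise, $|u_\e-u_B|\le C|\Xi(u_\e)-\sigma\chi_B|+C\sqrt{W(u_\e)}$. Therefore
\[
\|u_\e(t)-u_B\|_{L^1(\Omega)}\le C\beta^{\frac1{n-1}}+o(1).
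\]
Choose $\beta_0$ so that $C\beta_0^{1/(n-1)}\le\eta/2$. By continuity, the solution stays within distance $\eta$ of $u_B$ on all of $[t_\e^*,\tau_\e(\beta))$, and the estimate holds there. On this interval
\[
\dot Y\ge cL^{1-n}\Phi(Y)^2\ge cL^{1-n-2N_1},
\]
while $Y\le CL^{n-1}$. Hence $\tau_\e(\beta)-t_\e^*\le L^C$.

Finally, let $s_\e\ge\tau_\e(\beta)$, so that $G_\e[u_\e(s_\e)]\le\sigma P(B)-\beta$. By (a) and conservation of mass, the family $u_\e(s_\e)$ is relatively compact, and each limit is some $u_F$ with $|F|=|B|$ and $P(F;\Omega)\le P(B)-\beta/\sigma$. The isoperimetric inequality in $\R^n$ gives $P(F)\ge P(B)$. Thus
\[
\HH^{n-1}(\partial^*F\cap\partial\Omega)=P(F)-P(F;\Omega)\ge\beta/\sigma .\qedhere
\]
\end{proof}

\end{document}
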